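\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[vmargin=30mm,hmargin=31mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,microtype}
\setlist{itemsep=0.5ex}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\pw}{pw}
\newcommand{\card}[1]{\lvert #1\rvert}
\newcommand{\sm}{\setminus}
\newcommand{\F}{\mathcal{F}}

\begin{document}

\begin{flushleft}
{\LARGE\bfseries On the parameterized complexity and the obstructions of path-width\par}
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent\textbf{Abstract.}
We consider the problem of ordering an $n$-element set so that a given connectivity function has value at most $k$ on every prefix. The least such $k$ is the path-width of the function. We prove that
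\begin{itemize}
\item the problem is fixed-parameter tractable (FPT), with running time $2^{O(k^2)}\cdot n^{O(1)}$, for every connectivity function given by an oracle, and
\item every excluded minor for the matroids of path-width at most $k$ has $2^{O(k)}$ elements, whether or not it is representable.
\end{itemize}
The bound $2^{O(k)}$ also holds for the obstructions for pathwidth, cutwidth and linear rank-width of graphs. In all four cases it is optimal up to the constant in the exponent.

\section{Introduction}

A \emph{connectivity function} on a finite set $V$ is a symmetric submodular function $f\colon 2^V\to\mathbb{Z}$ with $f(\emptyset)=0$. The \emph{width} of an ordering of $V$ is the largest value of $f$ on a prefix, and the \emph{path-width} $\pw(f)$ is the least width of an ordering. This notion covers
\begin{enumerate}
\item the pathwidth, cutwidth and linear rank-width of graphs, and
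\item the path-width of matroids, and hence the \emph{trellis state complexity of linear codes} (cf.~\cite{kashyap}).
\end{enumerate}
We are interested in how fast path-width can be computed, and in how large a minimal object of path-width greater than $k$ can be.

\paragraph{Parameterized path-width.} The computational problem is the following.

\medskip
\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textsc{Path-Width}\\
\textbf{Input:} An $n$-element set $V$, an oracle for a connectivity function $f$ on $V$, an integer $k\ge0$\\
\textbf{Parameter:} $k$\\
\textbf{Question:} Is there an ordering of $V$ of width at most $k$?
\end{minipage}}
\medskip

Nagamochi~\cite{nagamochi}, extending work of Tamaki~\cite{tamaki}, solved this problem in time $n^{O(k)}$. FPT algorithms are known for pathwidth~\cite{bk}, for cutwidth~\cite{tsb}, and for linear rank-width and matroids represented over a fixed finite field~\cite{jko}. The oracle problem for \emph{branch-width}, raised for matroids by Hlin\v{e}n\'y~\cite{hlineny}, was recently shown to be FPT by Korhonen and Oum~\cite{ko}. To our knowledge, the question for path-width has remained open, even for matroids given by a rank oracle. We answer it in Theorem~\ref{thm:fpt}.

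Our approach shares a tool with the algorithm of Fomin, Golovach and Korhonen~\cite{fgk} for cutting a few vertices from a graph. They compute sets bounded by minimum important separators~\cite{marx}, and uncross an unknown solution against them to show that it either swallows or avoids each one. In the same spirit, we use important separators to compute a set $R$ that some optimal ordering lists consecutively. Uncrossing alone does not achieve this. The cost of passing through $R$ is added to the cost already being paid outside $R$, so an optimal ordering may have to handle a difficult part of $R$ at another time. We therefore look for a set $R$ with two disjoint parts that are each as difficult as the whole. Any ordering that pays for both has room for all of $R$, and so the rest of $R$ can be discarded. Our main structural result is that such a set exists as soon as $n\ge 2^{c(\pw(f)+1)}$, for an absolute constant $c$.

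\paragraph{Obstructions.} The same result bounds the size of minimal obstructions; see Table~\ref{tab}. The earlier bounds in the table come from the method of Lagergren~\cite{lagergren}, which finds two linked cuts with equal dynamic programming tables and removes everything between them. For matroids, this gives a bound only over a fixed finite field $\mathbb{F}$. We are not aware of an earlier proof that matroids of path-width at most $k$ have finitely many excluded minors. For branch-width this was shown by Geelen, Gerards, Robertson and Whittle~\cite{ggrw}.

Like Lagergren, we remove the part between two linked cuts, and like Kant\'e, Kim, Kwon and Oum~\cite{kkko}, we do so with the linking theorems of Tutte and Oum. What is new is the choice of the two cuts, which involves no tables. Obstructions of size $2^{\Omega(k)}$ are known for all four measures~\cite{kty,jkwo,tuk,gr}.

\begin{table}[t]
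\centering
\begin{tabular}{l|l|l|l}
Measure & Containment & Earlier bound & This paper\\ \hline
Matroid path-width & minor & $2^{\card{\mathbb{F}}^{O(k^2)}}$ over $\mathbb{F}$, \cite{kkko}\rule{0pt}{3.2ex} & $2^{O(k)}$, Thm~\ref{thm:matroid}\\
Linear rank-width & pivot-minor & $2^{2^{O(k^2)}}$, \cite{kkko} & $2^{O(k)}$, Thm~\ref{thm:lrw}\\
Pathwidth & minor & $2^{O(k^4)}$, \cite{lagergren} & $2^{O(k)}$, Thm~\ref{thm:pw}\\
Cutwidth & immersion & $2^{O(k^3\log k)}$, \cite{gprtw} & $2^{O(k)}$, Thm~\ref{thm:cw}
\end{tabular}
\caption{Upper bounds on the size of a minimal obstruction for width at most $k$.}\label{tab}
\end{table}

\section{Definitions and preliminaries}

\paragraph{Orderings and chains.} The prefixes and suffixes of an ordering are regarded as sets, and include the empty set and the whole set. A \emph{chain of length $r$} is a sequence $D_0\subset\dots\subset D_r$ in which each set has one element more than the previous one. We write $[X,Y]$ for the family of all $W$ with $X\subseteq W\subseteq Y$. Monotonicity of set functions refers to inclusion. An oracle call counts as one step.

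\paragraph{Submodularity.} A connectivity function satisfies $f(X)=f(V\sm X)\ge0$ and
\begin{align}
f(X\cap Y)+f(X\cup Y)&\le f(X)+f(Y),\label{eq:sub}\\
f(X\sm Y)+f(Y\sm X)&\le f(X)+f(Y).\label{eq:pos}
\end{align}
The minimizers of any submodular function on $[X,Y]$ are closed under union and intersection. The largest and the smallest one can be found in polynomial time by submodular function minimization~\cite{schrijver}. For disjoint $X,Y\subseteq V$, let $\kappa(X,Y)$ be the minimum of $f$ on $[X,V\sm Y]$.

A set $D\subseteq Z$ \emph{spans} $Z$ if $f(Y)\ge f(Z)$ for all $Y\in[D,Z]$. Every superset of $D$ in $Z$ then spans $Z$ too. Spanning is transitive: if $D$ spans $Z$ and $Z$ spans $R$, then every $Y\in[D,R]$ satisfies $f(Y)\ge f(Y\cap Z)-f(Z)+f(Y\cup Z)\ge f(R)$.

\begin{lemma}\label{lem:mono}
Let $A,Q,C\subseteq V$ be disjoint, and let $g(D)=\kappa(A\cup D,\,C\cup(Q\sm D))$ for $D\subseteq Q$. Then $g$ is submodular, $f(D)-g(D)$ is nondecreasing in $D$, and $f(Q\sm D)-g(D)$ is nonincreasing in $D$.
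\end{lemma}

\begin{proof}
The value $g(D)$ is the minimum of $f(W)$ over all $W\in[A,V\sm C]$ with $W\cap Q=D$. Submodularity follows by applying \eqref{eq:sub} to two such minimizers. If $W$ attains $g(D)$ and $D\subseteq D'\subseteq Q$, then
\[g(D)+f(D')\ge f(W\cap D')+f(W\cup D')\ge f(D)+g(D').\]
This is the second claim. The third follows from it by exchanging $A$ and $C$.
\end{proof}

\paragraph{Reducts.} A connectivity function $f'$ on $U\subseteq V$ is a \emph{reduct} of $f$ if $f-f'$ is nondecreasing on the subsets of $U$. A reduct of a reduct is a reduct. Since both functions vanish on $\emptyset$, we have $f'\le f$, and if $f'(W)=f(W)$, then $f'$ and $f$ agree on all subsets of $W$.

By Lemma~\ref{lem:mono} with $A=C=\emptyset$, the \emph{restriction} $f_U(X)=\kappa(X,U\sm X)$ is a reduct. It can be evaluated in polynomial time, and $(f_U)_{U'}=f_{U'}$ for $U'\subseteq U$. As $f_U(X\cap U)\le f(X)$, an ordering for $f$ induces an ordering for $f_U$ of no larger width.

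\paragraph{Important sets.} For the rest of this section, $g$ is a nonnegative integer-valued submodular function on the subsets of an $s$-element set $Z$, where $s\ge2$. It need not be symmetric. A set $W\subseteq F\subseteq Z$ is \emph{important in $F$} if $g(W')>g(W)$ whenever $W\subsetneq W'\subseteq F$. This is the abstract form of an important separator, and the next proof uses the same containment argument as~\cite{marx,fgk}.

\begin{lemma}\label{lem:imp}
The sets of value at most $t$ that are important in $F$ can be listed in time $s^{O(t+1)}$.
\end{lemma}

\begin{proof}
For $T\subseteq F$, let $W_T$ be the largest minimizer of $g$ on $[T,F]$; it is important. Now let $W$ be important with $g(W)\le t$, and let $T\subseteq W$. Since $g(W\cap W_T)\ge g(W_T)$, submodularity gives $g(W\cup W_T)\le g(W)$, and hence $W_T\subseteq W$. If $W_T\ne W$, then adding an element of $W\sm W_T$ to $T$ increases $g(W_T)$, which never exceeds $t$. Starting from $T=\emptyset$, we reach $W=W_T$ with $\card{T}\le t$. It suffices to try all such $T$.
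\end{proof}

\paragraph{Orderings of small ground sets.} A \emph{$t$-chain} is a chain on which $g$ is at most $t$. Part (a) of the next lemma is essentially due to Nagamochi~\cite{nagamochi}; we include a short proof.

\begin{lemma}\label{lem:xp}
In time $s^{O(t+1)}$ we can find each of the following, or report that it does not exist:
\begin{enumerate}[label=\textup{(\alph*)}]
\item a $t$-chain from a given set $X$ to a given set $Y\supseteq X$;
\item a $t$-chain from some subset of a given set $F$ to some superset of a given set $F'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume that $g(X),g(Y)\le t$ and $\card{Y\sm X}\ge2$. Try all choices of the second set $X'$ and the second-to-last set $Y'$ of the chain. Let $m$ be the minimum of $g$ on $[X',Y']$, and discard the choice if $m>t$. Suppose that $W$ attains this minimum and $(D_i)$ is a $t$-chain from $X'$ to $Y'$. By submodularity, both $g(D_i\cap W)$ and $g(D_i\cup W)$ are at most $g(D_i)$. After removing repetitions, these sets form a $t$-chain from $X'$ to $Y'$ through $W$.

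Repeating this, we may route the chain through all members of a maximal nested family $W_1\subset\dots\subset W_q$ of minimizers. Such a family can be computed greedily in polynomial time. We recurse on the consecutive pairs in $X',W_1,\dots,W_q,Y'$. All sets strictly between the members of such a pair have value greater than $m$. The recursion therefore has depth at most $t+2$, and each call makes at most $s^3$ further calls.

(b) Let $D_0,\dots,D_r$ be a solution, and let $W$ be the largest minimizer on $[D_0,F]$. Then $W$ is important in $F$. Since $D_i\cap W\in[D_0,F]$, we have $g(D_i\cup W)\le g(D_i)$, so we may assume that $D_0=W$. Next let $W'$ be the smallest minimizer on $[F'\cup W,D_r]$. In the same way $g(D_i\cap W')\le g(D_i)$, so we may also assume that $D_r=W'$. The set $Z\sm W'$ is important in $Z\sm(F'\cup W)$ for the submodular function $D\mapsto g(Z\sm D)$. We list the candidates for $W$ and $W'$ by Lemma~\ref{lem:imp} and apply (a).
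\end{proof}

\section{Path-width parameterized by $k$}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:fpt}
\textsc{Path-Width} can be solved in time $2^{O(k^2)}\cdot n^{O(1)}$. For a YES-instance, an ordering of width at most $k$ is found within the same time.
\end{theorem}

We will shrink the ground set to size $2^{O(k)}$ and then apply Lemma~\ref{lem:xp}. The elements to be removed come from the following configuration.

\begin{definition}
Let $P,B_1,B_2\subseteq V$ be disjoint and non-empty, and put $B=B_1\cup B_2$ and $R=P\cup B$. These sets, together with an ordering of $R$ that has $P\cup B_1$ as a prefix, form a \emph{tube} if there are integers $\beta,\eta\ge0$ such that
\begin{enumerate}[label=(T\arabic*)]
\item $f$ has value $\beta$ on each of $B_1$, $B_2$, $B$, $P\cup B_1$ and $R$, and $B$ spans $R$;
\item $f$ is at most $\beta+\eta$ on every prefix and every suffix of the ordering of $R$;
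\item for $i=1,2$, \emph{every} ordering of $B_i$ has a prefix $D$ such that both $D$ and $B_i\sm D$ span $R$, and $f(B_i\sm D)\ge\beta+\eta$.
\end{enumerate}
\end{definition}

Thus $\eta$ bounds the extra cost of passing through $R$, and each of $B_1$ and $B_2$ forces this cost by itself. We first check that this makes $P$ irrelevant.

\begin{lemma}\label{lem:lift}
Suppose that we are given a tube, and that $f'$ is a reduct of $f$ on $V\sm P$ with $f'(B)=\beta$. From an ordering of width at most $k$ for $f'$ we can compute, in polynomial time, an ordering of width at most $k$ for $f$.
\end{lemma}

\begin{proof}
Since $f'(B)=f(B)$, the two functions agree on all subsets of $B$. For $W=V\sm(P\cup B_1)$, this gives $f'(W)=f'(B_1)=\beta=f(W)$, so they also agree on all subsets of $W$. Using complements for the second identity, we obtain for all $Y\subseteq V\sm P$ that
\begin{equation}\label{eq:agree}
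f'(Y)=f(Y)\ \text{ if } Y\cap B_1=\emptyset,\qquad f'(Y)=f(Y\cup P)\ \text{ if } B_1\subseteq Y.
\end{equation}

For $i=1,2$, the given ordering has a prefix $X_i$ such that $X_i\cap B_i$ is a set $D$ as in (T3). Let $X=X_j$ be the longer of the two, and let $O=X\sm B$. By \eqref{eq:pos},
\[f'(X\sm B_j)\le f'(X)+f'(B_j)-f'(B_j\sm X)\le k-\eta.\]
The set $X\cap B_{3-j}$ spans $R$, so its value is at least $\beta$. Applying \eqref{eq:sub} to $X\sm B_j$ and $B_{3-j}$, we get
\begin{equation}\label{eq:room}
f'(O\cup B_{3-j})\le k-\eta.
\end{equation}

The new ordering lists first $O$, then $R$, and then the remaining elements. Outside $R$ we keep the given relative order. Inside $R$ we use the ordering of the tube if $j=2$, and its reverse if $j=1$.

A prefix that avoids $R$ has the form $Y\sm B$, where $Y\subseteq X$ is a prefix of the given ordering. As $B\sm Y$ contains $B_j\sm X$, its value is at least $\beta$. Hence $f(Y\sm B)=f'(Y\sm B)\le f'(Y)\le k$ by \eqref{eq:agree} and \eqref{eq:pos}. A prefix that contains $R$ has the form $Y\cup R$, where $Y\supseteq X$ is a prefix of the given ordering. Now $Y\cap B$ has value at least $\beta$, and $f(Y\cup R)=f'(Y\cup B)\le f'(Y)\le k$ by \eqref{eq:agree} and \eqref{eq:sub}.

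The other prefixes have the form $O\cup D$, where $D$ is a prefix of the chosen ordering of $R$. Let $D^*=P\cup B_1$ if $j=2$, and $D^*=B_2$ if $j=1$. Then $D^*$ is also such a prefix, $f(D^*)=f(R\sm D^*)=\beta$, and $f(O\cup D^*)\le k-\eta$ by \eqref{eq:agree} and \eqref{eq:room}. If $D\supseteq D^*$, then \eqref{eq:sub} and (T2) give
\[f(O\cup D)\le f(O\cup D^*)+f(D)-f(D^*)\le k.\]
If $D\subseteq D^*$, then \eqref{eq:pos} and (T2) give
\[f(O\cup D)\le f(O\cup D^*)+f(R\sm D)-f(R\sm D^*)\le k.\]
To compute the ordering, it is enough to try every position and both directions for $R$.
\end{proof}

We next show how to find a tube. A \emph{segment} is a triple $S=(A,Q,C)$ of disjoint subsets of $V$, not necessarily covering $V$, together with an ordering of $Q$. Its \emph{size} is $\card{Q}$. Let $g_S$ be the function of Lemma~\ref{lem:mono}, and define
\begin{align*}
h(S)&=\max\{g_S(D): D\text{ is a prefix of }Q\},\\
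\mu(S)&=\min\{g_S(D):D\subseteq Q\}=\kappa(A,C),\\
\tau(S)&=f(Q)-g_S(\emptyset)-g_S(Q).
\end{align*}
A segment $S'$ is \emph{no worse} than $S$ if $h(S')\le h(S)$, $\mu(S')\ge\mu(S)$ and $\tau(S')\le\tau(S)$. It is \emph{better} if, in addition, one of these inequalities is strict. A chain $D_0\subset\dots\subset D_r$ of subsets of $Q$ \emph{cuts out} the segment $(A\cup D_0,\ D_r\sm D_0,\ C\cup(Q\sm D_r))$, ordered along the chain.

\begin{lemma}\label{lem:cutout}
If $g_S\le h(S)$ on a chain, then the segment $S'$ that it cuts out is no worse than $S$.
\end{lemma}

\begin{proof}
We have $g_{S'}(D)=g_S(D_0\cup D)$, which settles the claims for $h$ and $\mu$. Apply Lemma~\ref{lem:mono} to $S$, and then to the triple $(A,D_r,C\cup(Q\sm D_r))$, whose function agrees with $g_S$. This gives
\[f(D_r)-g_S(D_r)\le f(Q)-g_S(Q),\qquad f(D_r\sm D_0)-g_S(D_0)\le f(D_r)-g_S(\emptyset).\]
The sum of these inequalities is $\tau(S')\le\tau(S)$.
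\end{proof}

We now try to build a tube inside a given segment. The attempt may fail, but only by revealing a better segment whose size is smaller by at most a constant factor.

\begin{lemma}\label{lem:step}
Let $S$ be a segment of size $s\ge200$ with $\tau(S)\le0$. In time $s^{O(h(S)+1)}\cdot n^{O(1)}$ we can find either a tube, or a better segment of size at least $s/60$.
\end{lemma}

\begin{proof}
Write $g,h,\mu,\tau$ for the data of $S$, and put $\beta=\tau+2\mu$ and $\eta=h-\mu$. Note that $\beta\le2h$. We perform four steps, and stop as soon as one of them returns a segment.

\smallskip\noindent\emph{Step 1.} Split the ordering into $11$ consecutive blocks, each of size at least $\lfloor s/11\rfloor$. Consider an odd-numbered block, lying between the prefixes $D'\subset D''$. If the minimum of $g$ on $[D',D'']$ exceeds $\mu$, return the segment cut out by the prefixes from $D'$ to $D''$. Otherwise take $M\in[D',D'']$ with $g(M)=\mu$, and move the elements of $M\sm D'$ to the front of the block, keeping the relative order within both parts. Each new prefix is $D\cap M$ or $D\cup M$ for an old prefix $D$. As $M$ minimizes $g$, its value is at most $g(D)\le h$.

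After all six odd blocks are treated, we have prefixes $M_0\subset\dots\subset M_5$ of value $\mu$. We call the sets $Z_i=M_{i+1}\sm M_i$, for $0\le i\le4$, the \emph{zones}. Each zone contains an even-numbered block. Let $S_i$ be the segment cut out by the prefixes from $M_i$ to $M_{i+1}$.

\smallskip\noindent\emph{Step 2.} If $\tau(S_i)<\tau$ for some $i$, return $S_i$. Otherwise, let $U$ be a union of consecutive zones, one of which is $Z_i$, and let $S_U$ be the corresponding segment. Lemma~\ref{lem:cutout} gives $\tau(S_i)\le\tau(S_U)\le\tau$, so equality holds. Both ends of $S_U$ have value $\mu$. Hence $f(U)=\beta$ for every such $U$, including the single zones.

\smallskip\noindent\emph{Step 3.} For each $i$, use Lemma~\ref{lem:imp} to compute the family $\F_i$ of sets that are important in $Z_i$ with respect to $f$ and have value less than $\beta$. Every subset of $Z_i$ that does not span $Z_i$ is contained in a member of $\F_i$.

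Suppose that some $F\in\F_i$ has $\card{F}\ge\card{Z_i}/3$. Writing $S_i=(A_i,Z_i,C_i)$, return $S'=(A_i,F,C_i)$ with the induced ordering. To see that $S'$ is better than $S$, note that $\mu(S')=\kappa(A_i,C_i)=\mu$, and that $g_{S'}(D\cap F)\le g_{S_i}(D)$ for all $D\subseteq Z_i$. Thus $h(S')\le h$ and $g_{S'}(\emptyset)=g_{S'}(F)=\mu$, so $\tau(S')=f(F)-2\mu<\tau$.

\smallskip\noindent\emph{Step 4.} Let $\F_i^+$ consist of the sets $F\cup\{x\}$ with $F\in\F_i\cup\{\emptyset\}$ and $x\in Z_i$. Each has fewer than $\card{Z_i}/3+1$ elements. For all $i$ and all $F_1,F_2\in\F_i^+$, use Lemma~\ref{lem:xp}(b) to search for an $(h-1)$-chain for $g_{S_i}$ from a subset of $F_1$ to a superset of $Z_i\sm F_2$. (There is none if $h=0$.) Such a chain has length more than $\card{Z_i}/3-2$. If one exists, return the segment it cuts out, which is better than $S$ by Lemma~\ref{lem:cutout}.

\smallskip
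These steps take the stated time, and any returned segment has size at least $\lfloor s/11\rfloor/3-2\ge s/60$. Assume from now on that nothing was returned. We claim that
\begin{itemize}
\item[$(*)$] every ordering of $Z_i$ has a prefix $D$ such that both $D$ and $Z_i\sm D$ span $Z_i$, and $g(M_i\cup D)\ge h$.
\end{itemize}
Indeed, let $D'$ be the shortest prefix that spans $Z_i$, and let $D''$ be the longest prefix whose complement spans $Z_i$. Each of $D'$ and $Z_i\sm D''$ is contained in a member of $\F_i^+$. Since $\card{Z_i}\ge6$, this implies $D'\subseteq D''$. As Step 4 found no chain, one of the prefixes from $D'$ to $D''$ is as required.

We show that $P=Z_0$, $B_1=Z_1\cup Z_2$ and $B_2=Z_3\cup Z_4$ form a tube, with the ordering obtained in Step 1. Let $U=Z_i\cup\dots\cup Z_j$, and put $e(D)=g(M_i\cup D)-\mu\ge0$ for $D\subseteq U$. By Lemma~\ref{lem:mono} for $S_U$, the function $f(D)-e(D)$ is nondecreasing, and it equals $\beta$ at $Z_i$ and at $U$. Likewise $f(U\sm D)-e(D)$ is nonincreasing, and it equals $\beta$ at $\emptyset$ and at $U\sm Z_j$. Therefore
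\begin{align}
f(D)&\le\beta+e(D),&&\text{with equality if } Z_i\subseteq D,\label{eq:left}\\
f(U\sm D)&\le\beta+e(D),&&\text{with equality if } Z_j\cap D=\emptyset.\label{eq:right}
\end{align}
Taking $U=R$ proves (T2). The equality cases show that the first and the last zone of $U$ both span $U$. So $Z_j$ spans $Z_0\cup\dots\cup Z_j$, which contains $Z_0$ and hence spans $R$. By transitivity every zone spans $R$. Together with Step 2, this proves (T1).

For (T3), fix an ordering of $U=Z\cup Z'$, where $Z=Z_i$ and $Z'=Z_{i+1}$. Apply $(*)$ to the induced ordering of $Z$, and use \eqref{eq:right}. We obtain a prefix $X$ of $U$ such that $Z\cap X$ and $Z\sm X$ span $Z$, and
\[f\bigl(U\sm(Z\cap X)\bigr)\ge\beta+\eta.\]
Next apply $(*)$ to the \emph{reverse} of the induced ordering of $Z'$, and use \eqref{eq:left}. We obtain a prefix $X'$ of $U$ such that $Z'\cap X'$ and $Z'\sm X'$ span $Z'$, and
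\[f\bigl(U\sm(Z'\cap X')\bigr)=f\bigl(Z\cup(Z'\sm X')\bigr)\ge\beta+\eta.\]
The two conclusions are symmetric, so we may assume that $X\subseteq X'$. Then $Z'\sm X$ spans $Z'$, and \eqref{eq:sub} applied to $U\sm X$ and $Z'$ gives
\[f(U\sm X)\ge f\bigl(U\sm(Z\cap X)\bigr)+f(Z'\sm X)-f(Z')\ge\beta+\eta.\]
Each of $X$ and $U\sm X$ contains a set spanning $Z$, and therefore spans $R$. This proves (T3).
\end{proof}

\begin{lemma}\label{lem:tube}
Let $N(\ell)=60^{3\ell+2}$. If $n\ge N(\ell)$, then from an ordering of width at most $\ell$ we can compute a tube in time $2^{O(\ell^2)}\cdot n^{O(1)}$.
\end{lemma}

\begin{proof}
Let $Q$ consist of the first $N(\ell)$ elements. The segment $(\emptyset,Q,V\sm Q)$ has $h\le\ell$ and $\mu=\tau=0$. Starting from it, apply Lemma~\ref{lem:step} until a tube is found. The conditions $h\le\ell$ and $\tau\le0$ are preserved. The integer $h-\mu+\tau$ starts at most at $\ell$ and decreases with each improvement. It is always at least $-2\ell$, since $h\ge\mu$ and $\tau\ge-2h$. So there are at most $3\ell$ improvements, and all segments have size between $60^2$ and $N(\ell)$.
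\end{proof}

We can now describe the algorithm. Suppose first that we know an ordering of width at most $3k$. While at least $N(3k)$ elements remain, we find a tube by Lemma~\ref{lem:tube} and pass to the restriction $f'$ of the current function to the elements outside $P$. The induced ordering still has width at most $3k$. Since $B$ spans $R$, we have $f'(B)=\beta$, so Lemma~\ref{lem:lift} applies. Once fewer than $N(3k)$ elements remain, we solve the problem by Lemma~\ref{lem:xp}(a) in time $2^{O(k^2)}\cdot n^{O(1)}$. A NO-answer is correct because restriction does not increase path-width. An ordering of width at most $k$ is lifted back to $V$ by at most $n$ applications of Lemma~\ref{lem:lift}. Every function that occurs is a restriction of $f$, and so can be evaluated in polynomial time.

The ordering of width $3k$ is supplied by iterative compression, as in~\cite{ko}. Every singleton is the difference of two prefixes, so by \eqref{eq:pos} we may reject if $f(\{v\})>2k$ for some $v$. Otherwise, let $V=\{v_1,\dots,v_n\}$ and $V_i=\{v_1,\dots,v_i\}$. By \eqref{eq:pos}, removing $v_{i+1}$ from a set raises its value by at most $2k$. Hence $f_{V_{i+1}}(X)\le f_{V_i}(X)+2k$ for $X\subseteq V_i$. Appending $v_{i+1}$ to an ordering of width at most $k$ for $f_{V_i}$ thus gives an ordering of width at most $3k$ for $f_{V_{i+1}}$. We solve the problem for $f_{V_1},\dots,f_{V_n}=f$ in turn, and reject at the first NO-answer. This proves Theorem~\ref{thm:fpt}.

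\section{Obstruction results}

Lemma~\ref{lem:lift} holds for arbitrary reducts, and the usual minor operations produce reducts. All the bounds in Table~\ref{tab} will follow from the next statement.

\begin{theorem}\label{thm:general}
Let $f$ be a connectivity function on $V$ with $\pw(f)\le\ell$ and $\card{V}\ge60^{3\ell+2}$. Then there are disjoint $X,Y\subseteq V$ with $X\cup Y\ne V$ such that every reduct $f'$ of $f$ on $X\cup Y$ with $f'(X)\ge\kappa(X,Y)$ satisfies $\pw(f')\ge\pw(f)$.
\end{theorem}

\begin{proof}
Take a tube by Lemma~\ref{lem:tube}, and let $X=B$ and $Y=V\sm R$. By (T1), $\kappa(X,Y)=\beta=f(B)$. As $f'\le f$, we have $f'(B)=\beta$, and Lemma~\ref{lem:lift} applies.
\end{proof}

The path-width of a matroid $M$ with ground set $E$ and rank function $r$ is the path-width of $\lambda_M(D)=r(D)+r(E\sm D)-r(E)$.

\begin{theorem}\label{thm:matroid}
Every excluded minor for the matroids of path-width at most $k$ has fewer than $60^{3k+5}$ elements. In particular, there are finitely many up to isomorphism.
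\end{theorem}

\begin{proof}
For $e\in E$ and $D\subseteq E\sm\{e\}$, we have
\[\lambda_M(D)-\lambda_{M\backslash e}(D)=\bigl(r(E\sm D)-r(E\sm(D\cup\{e\}))\bigr)-\bigl(r(E)-r(E\sm\{e\})\bigr).\]
This is at most $1$, and it is nondecreasing in $D$ because $r$ is submodular. So deletion gives a reduct. So does contraction, since $\lambda_M$ is invariant under duality.

An excluded minor $M$ therefore has path-width exactly $k+1$. Suppose that it has at least $60^{3k+5}$ elements, and take $X,Y$ from Theorem~\ref{thm:general}. Tutte's linking theorem~\cite{tutte} states that for any disjoint $X,Y\subseteq E$ there is a minor $M'$ with ground set $X\cup Y$ and $\lambda_{M'}(X)=\kappa(X,Y)$. This is a proper minor of path-width greater than $k$, a contradiction.
\end{proof}

For a simple graph $G$, let $\rho_G(D)$ be the binary rank of the submatrix of the adjacency matrix with rows $D$ and columns $V(G)\sm D$. The \emph{linear rank-width} of $G$ is $\pw(\rho_G)$. A \emph{pivot-minor} is obtained by vertex deletions and pivots, and pivots do not change $\rho_G$~\cite{oum}. Pivot-minors are vertex-minors, so the next theorem covers excluded vertex-minors as well.

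\begin{theorem}\label{thm:lrw}
Suppose that $G$ has linear rank-width greater than $k$, and that no pivot-minor with fewer vertices does. Then $G$ has fewer than $60^{3k+5}$ vertices.
\end{theorem}

\begin{proof}
For $v\notin D$, the difference $\rho_G(D)-\rho_{G-v}(D)$ is $0$ if the column of $v$ is a linear combination of the other columns of the submatrix, and $1$ otherwise. Shrinking $D$ removes rows and adds columns, which preserves such a combination. Hence pivot-minors give reducts, and $\pw(\rho_G)=k+1$. By Oum's linking theorem~\cite{oum}, for any disjoint $X,Y\subseteq V(G)$ there is a pivot-minor $G'$ on $X\cup Y$ with $\rho_{G'}(X)=\kappa(X,Y)$. The bound now follows from Theorem~\ref{thm:general} as before.
\end{proof}

The pathwidth of a graph is defined through path decompositions, so it needs a short translation.

\begin{theorem}\label{thm:pw}
Every minor-minimal graph $G$ of pathwidth greater than $k$ has fewer than $60^{3k+8}$ edges.
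\end{theorem}

\begin{proof}
For a multigraph $H$, possibly with loops, and $D\subseteq E(H)$, let $f_H(D)$ count the \emph{boundary vertices} of $D$, that is, those incident with both $D$ and $E(H)\sm D$. This is a connectivity function. Sorting the edges along a path decomposition shows that $\pw(f_H)$ is at most the pathwidth of $H$ plus one.

The graph $G$ has pathwidth $k+1$ and no isolated vertices. Let $2G$ be obtained by doubling every edge. In any ordering of $E(2G)$, the boundaries of the prefixes form a path decomposition of $G$, since both ends of an edge are on the boundary between its two copies. Hence $\pw(f_{2G})=k+2$. Choose a minor $H$ of $2G$ with $\pw(f_H)\ge k+2$ and as few edges as possible. Its underlying simple graph is a minor of $G$ of pathwidth greater than $k$, and so is isomorphic to $G$. Thus $\pw(f_H)=k+2$ and $\card{E(G)}\le\card{E(H)}$.

We check that minors give reducts. Let $e\notin D$. Deleting $e$ lowers $f_H(D)$ by the number of ends of $e$ whose set of other incident edges is non-empty and contained in $D$. Contracting a non-loop $e$ lowers $f_H(D)$ by one if both ends are incident with $D$. It lowers it by one more if the set of edges at the new vertex is non-empty and contained in $D$. All these quantities are nondecreasing in $D$.

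Suppose that $\card{E(H)}\ge60^{3k+8}$, and take $X,Y$ from Theorem~\ref{thm:general}. Let $V_X$ and $V_Y$ be the sets of ends of the edges in $X$ and $Y$. Suppose that a vertex set $T$ meets all $V_X$--$V_Y$ paths. Add to $X$ all edges incident with the components of $H-T$ that meet $V_X$. The resulting set avoids $Y$ and has its boundary in $T$, so $\card{T}\ge\kappa(X,Y)$. By Menger's theorem, there are $\kappa(X,Y)$ disjoint $V_X$--$V_Y$ paths, and if they are minimal, they use no edge of $X\cup Y$. Contract these paths and delete all other edges outside $X\cup Y$. The resulting minor $H'$ has fewer edges than $H$, and $f_{H'}(X)\ge\kappa(X,Y)$. Therefore $\pw(f_{H'})\ge k+2$, contrary to the choice of $H$.
\end{proof}

Our last application is to \emph{cutwidth}, the path-width of the function that counts the edges of a multigraph leaving a vertex set.

\begin{theorem}\label{thm:cw}
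Every immersion-minimal multigraph $G$ of cutwidth greater than $k$ has fewer than $60^{3k+5}$ vertices.
\end{theorem}

\begin{proof}
Deleting an edge shows that $G$ has cutwidth $k+1$. Suppose that the bound fails, take $X,Y$ from Theorem~\ref{thm:general}, and let $P=V(G)\sm(X\cup Y)$. By Menger's theorem, there are $\kappa(X,Y)$ edge-disjoint $X$--$Y$ paths with all inner vertices in $P$. Let $G'$ be obtained from $G-P$ by adding an edge between the ends of each of these paths that has an inner vertex. Then $G'$ is a proper immersion of $G$, with at least $\kappa(X,Y)$ edges between $X$ and $Y$.

For $D\subseteq X\cup Y$, the cut of $D$ in $G$ exceeds its cut in $G'$ by the number of edges between $D$ and $P$ that lie on none of the paths, plus twice the number of new edges with both ends in $D$. This is nondecreasing in $D$, so $G'$ gives a reduct. Hence $G'$ has cutwidth greater than $k$, a contradiction.
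\end{proof}

\end{document}
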